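\documentclass[a4paper]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\No}{\mathcal{N}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Of}{\mathcal{O}_F}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\sgn}{sgn}

\title{On sup-norm bounds for arithmetic surfaces:\\ Galois conjugates and an exponent below $3/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

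\begin{document}
\maketitle

\begin{abstract}
Consider a congruence arithmetic hyperbolic surface whose trace field has sufficiently many automorphisms. We prove unconditionally that every Hecke--Maa\ss\ form on it with large spectral parameter $t$ has sup-norm $O(t^{41/110+\epsilon})$. This is below the exponent $5/12$ of Iwaniec and Sarnak, and below the exponent $3/8$ that their method gives with an optimal amplifier. On an arbitrary congruence surface the same bound holds on compact sets, with $O(\log\log X)$ exceptions among the forms with $t\leq X$.
\end{abstract}

\tableofcontents

\section{Introduction}

An $L^2$-normalized eigenfunction with eigenvalue $\frac14+t^2$ on a compact hyperbolic surface is $O(t^{1/2})$, and is expected to be $O(t^{\epsilon})$. For Hecke--Maa\ss\ forms on arithmetic surfaces, Iwaniec and Sarnak \cite{IS} proved the bound $t^{5/12+\epsilon}$. Their theorem was extended to number fields in \cite{BHMM}, and to arbitrary level and central character by Assing \cite{As}. Over totally real fields the spectral exponent in these works is still $5/12$.

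One reason is that the Hecke eigenvalues $\lambda(\p)$ might be very small for nearly all primes up to a power of $t$. The amplifier must then be supported on squares of primes. If one knew that
\begin{equation}\label{eq:hyp}
\sum_{\No\m\leq L}|\lambda(\m)|\gg L^{1-\epsilon}
\end{equation}
for $L=t^{1/4}$, the same method would give the exponent $3/8$; see \cite[Remark~1.6]{IS} and \cite{Yo}. This exponent has been obtained for Eisenstein series \cite{Yo}, for dihedral forms \cite{Hu}, and for a density one set of cusp forms \cite{Ju}. The exponent $1/3$ is known for Eisenstein series \cite{Bl}. For cusp forms on the modular surface it follows from the Lindel\"of hypothesis through \cite{Yo2}. We know of no published exponent below $5/12$ that is valid for all Hecke--Maa\ss\ forms on even one surface.

In this paper we prove \eqref{eq:hyp} for all forms on infinitely many commensurability classes of compact surfaces. A large sieve shows that the estimate fails in a prescribed way for only boundedly many representations, with a bound that does not depend on the number field. But if it fails for one representation, it fails in the same way for all its Galois conjugates. A form on a surface singles out one real place of the field, so these conjugates are distinct. Thus no form is exceptional once the field has enough automorphisms.

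We then pass the exponent $3/8$ by finding cancellation on the geometric side of the pre-trace formula, in the sum over the trace.

\subsection{Set-up and basic definitions}

Let $F$ be a totally real field of degree $n$ with real places $v_1,\dots,v_n$. We write $\No$ for the norm of an ideal. Let $B$ be a quaternion algebra over $F$ which is split at $v_1$ and ramified at $v_2,\dots,v_n$, and put $G=B^{\times}$. For $x$ in $F$ or $B$ we write $x_j$ for its image at $v_j$. Fix a maximal order $\mathcal{O}\subset B$ and a positive integer $q$ divisible by all finite primes that ramify in $B$. Put
\[
K_{\infty}=\R^{\times}SO_2(\R)\times\prod_{j\geq2}B_{v_j}^{\times},\qquad
K(q)=\hat{\mathcal{O}}^{\times}\cap(1+q\hat{\mathcal{O}}),\qquad
\mathcal{X}=G(F)\backslash G(\A_F)/K_{\infty}K(q).
\]
Then $\mathcal{X}$ is a finite union of hyperbolic surfaces, and it is compact unless $B=M_2(\Q)$. Every congruence arithmetic surface with invariant trace field $F$ is covered by a component of such a space.

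A \emph{Hecke--Maa\ss\ form} is a function $\phi$ on $\mathcal{X}$ with $\Vert\phi\Vert_2=1$ which generates an irreducible, infinite dimensional cuspidal representation of $G(\A_F)$. We denote its Laplace eigenvalue by $\frac14+t^2$, and the Jacquet--Langlands transfer of its representation to $GL_2$ by $\pi$. The Hecke eigenvalues $\lambda(\m)=\lambda_{\pi}(\m)$ are normalized so that the Ramanujan conjecture reads $|\lambda(\p)|\leq2$.

The adjoint lift $\Ad\pi$ is an isobaric sum of at most three cuspidal representations, which we call its \emph{constituents}. The \emph{conjugates} of a constituent $\Pi$ are the representations $\Pi\circ\sigma$ with $\sigma\in\Aut(F)$.

\subsection{Statement of results}

\begin{theorem}\label{th:main}
There is an absolute constant $n_0\geq2$ with the following property. If $\sharp\Aut(F)\geq n_0$, then every Hecke--Maa\ss\ form on $\mathcal{X}$ satisfies
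\[
\Vert\phi\Vert_{\infty}\ll_{\mathcal{X},\epsilon}(1+|t|)^{\frac{41}{110}+\epsilon}.
\]
\end{theorem}

Note that $\frac{41}{110}=\frac38-\frac1{440}$. The theorem applies to every totally real Galois field of degree at least $n_0$, such as $\Q(\cos\frac{2\pi}{N})$ for large $N$. For the remaining fields, and in particular for the modular surface, we have to allow a very thin exceptional set.

\begin{theorem}\label{th:all}
Let $F$ be any totally real field and let $\epsilon>0$. There is a set $\mathcal{E}$ of cuspidal representations, of which $O_{\mathcal{X},\epsilon}(\log\log X)$ have $|t|\leq X$, such that every Hecke--Maa\ss\ form on $\mathcal{X}$ with $\pi\notin\mathcal{E}$ satisfies
\[
\sup_{g\in\Omega}|\phi(g)|\ll_{\mathcal{X},\Omega,\epsilon}(1+|t|)^{\frac{41}{110}+\epsilon}
\]
for every compact $\Omega\subset\mathcal{X}$.
\end{theorem}

The lower bound for the amplifier holds over any number field, for arbitrary level and central character.

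\begin{theorem}\label{th:amp}
For each $0<\theta<1$ there is a number $n(\theta)$ with the following property. Let $F$ be a number field, and let $Q$ be large in terms of $F$ and $\theta$. Let $\pi$ be a unitary cuspidal representation of $GL_2(\A_F)$ with analytic conductor at most $Q$. Suppose that each constituent of $\Ad\pi$ has at least $n(\theta)$ distinct conjugates. Then
\[
\sum_{\No\m\leq L}|\lambda_{\pi}(\m)|\gg_{\theta}\frac{L}{(\log L)^3}\qquad\text{for }Q^{\theta}\leq L\leq Q.
\]
Here $\m$ may be restricted to products of two unramified primes of norm at least $L^{1/4}$.
\end{theorem}

We will take $n_0=n(1/9)$. Our last theorem concerns Hilbert--Maa\ss\ forms, as in \cite{As,BHMM}. Here we allow $B$ to split at any non-empty set $S$ of real places. We define $\mathcal{X}$ and its Hecke--Maa\ss\ forms as before, with a factor $\R^{\times}SO_2(\R)$ in $K_{\infty}$ for each $v\in S$.

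\begin{theorem}\label{th:hilbert}
In this setting, suppose that each constituent of $\Ad\pi$ has at least $n_0$ distinct conjugates. Then for compact $\Omega\subset\mathcal{X}$ we have
\[
\sup_{g\in\Omega}|\phi(g)|\ll_{\mathcal{X},\Omega,\epsilon}\prod_{v\in S}(1+|t_v|)^{\frac38+\epsilon}.
\]
\end{theorem}

If $F$ is Galois of prime degree at least $n_0$, this covers every non-dihedral form whose adjoint lift is not Galois invariant.

\begin{rem}
The constant $n_0$ is effective, but the value given by our proof is enormous. We cannot remove the exceptional set in Theorem~\ref{th:all} for $F=\Q$. We also do not track the level in our sup-norm bounds.
\end{rem}

\subsection{Guide to the rest of the paper}

Section~\ref{sec:amp} contains the proof of Theorem~\ref{th:amp}. Counting exceptions with a large sieve applied to products of many primes is Linnik's method \cite{Li}, which Duke and Kowalski \cite{DK} carried over to automorphic forms. Selberg weights that depend on the representation were used by Thorner and Zaman \cite{TZ}. We need a version whose constant is independent of the field, so we give a full proof. Our use of conjugates is similar in spirit to Stark's descent of exceptional zeros \cite{St}.

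Section~\ref{sec:boxes} contains a counting lemma and a version of van der Corput's fourth derivative test for sums over field elements. In Section~\ref{sec:bulk} we apply both to the amplified pre-trace inequality. The sup-norm bounds are deduced in Section~\ref{sec:endgame}.

\section{The lower bound for the amplifier}\label{sec:amp}

In this section $F$ is any number field, and implied constants depend only on their subscripts. The parameter $C$ is always large in terms of $F$, and in terms of $\eta$ where $\eta$ appears.

\subsection{Rankin--Selberg preliminaries}

Write $C(\cdot)$ for the analytic conductor. Let $\mathfrak{F}(C)$ be the set of all $\Pi$ with $C(\Pi)\leq C$ that are constituents of $\Ad\pi$ for some unitary cuspidal $\pi$ on $GL_2(\A_F)$. Let $a_{\Pi}(\p)$ be the sum of the Satake parameters if $\Pi_{\p}$ is unramified, and $0$ otherwise. We extend $a_{\Pi}$ to a multiplicative function supported on square-free ideals. We use the following known facts.

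\begin{enumerate}
\item The constituents are unitary and self-dual, so $a_{\Pi}$ is real. The lift $\Ad\pi$ is either cuspidal, or the sum of a cuspidal representation of $GL_2$ and its central character, or the sum of three characters. The characters that occur are quadratic and non-trivial. If $\pi_{\p}$ is unramified, then
\begin{equation}\label{eq:A}
A_{\pi}(\p):=\sum_{\Pi}a_{\Pi}(\p)=|\lambda_{\pi}(\p)|^2-1,
\end{equation}
where $\Pi$ runs over the constituents \cite{GJ}. We use the same sum to define $A_\pi(\p)$ at ramified primes.

\item The function $L(s,\Pi\times\Pi')$ is an Euler product of degree at most $9$ with the usual functional equation. Its completion has order one, and is entire apart from simple poles at $0$ and $1$ when $\Pi=\Pi'$. Moreover $C(\Pi\times\Pi')\ll_FC(\Pi)^3C(\Pi')^3$ and $C(\Pi)\ll_FC(\pi)^4$. See \cite[Chapter~5]{IK} and \cite{BH}.

\item The Dirichlet series $-\frac{L'}{L}(s,\Pi\times\Pi)$ has non-negative coefficients \cite[Lemma~a]{HR}.

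\item The bound $7/64$ towards the Ramanujan conjecture holds for $\pi$ at all places \cite{BB}. Hence the local roots of $L(s,\Pi)$ and $L(s,\Pi\times\Pi')$ are bounded by $\No\p^{7/32}$ and $\No\p^{7/16}$ respectively. The corresponding bounds hold at infinity.
\end{enumerate}

The first lemma is a standard consequence of positivity; compare \cite{ST}.

\begin{lemma}\label{lm:mertens}
For $\Pi\in\mathfrak{F}(C)$ and $y\geq2$ we have
\[
\sum_{\No\p\leq y}\frac{a_{\Pi}(\p)^2\log\No\p}{\No\p}\ll\log(Cy).
\]
\end{lemma}
\begin{proof}
Let $1<s\leq2$. In the Hadamard factorization each zero $\varrho$ contributes $\Re\frac1{s-\varrho}\geq0$. Therefore
\[
-\frac{L'}{L}(s,\Pi\times\Pi)\leq\frac1{s-1}+\frac12\log C(\Pi\times\Pi)+O_F(1)\leq\frac1{s-1}+4\log C.
\]
Take $s=1+1/\log(Cy)$, and keep on the left only the unramified primes of norm at most $y$.
\end{proof}

Fix a smooth function $W$ with $0\leq W\leq1$, supported in $[\frac12,4]$ and equal to $1$ on $[1,2]$. Let $g_{\Pi}$ be multiplicative with $g_{\Pi}(\p)=a_{\Pi}(\p)^2/(\No\p+a_{\Pi}(\p)^2)$.

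\begin{lemma}\label{lm:RS}
There are numbers $r_{\Pi}\geq0$ such that for $\Pi,\Pi'\in\mathfrak{F}(C)$, square-free $\dd$ and $Y\geq1$ we have
\[
\sum_{\dd\mid\n}\frac{a_{\Pi}(\n)a_{\Pi'}(\n)}{\No\n}W\Big(\frac{\No\n}{Y}\Big)
=\delta_{\Pi=\Pi'}\,r_{\Pi}\,g_{\Pi}(\dd)+O_F(C^{10}Y^{-1/20}).
\]
\end{lemma}
\begin{proof}
Write
\[
\sum_{\dd\mid\n}a_{\Pi}(\n)a_{\Pi'}(\n)\No\n^{-s}=L(s,\Pi\times\Pi')H_{\dd}(s),
\]
and let $\Re s\geq\frac{19}{20}$. The Euler factor of $H_{\dd}$ at an unramified prime not dividing $\dd$ is $1+O(\No\p^{7/8-19/10})$. At a prime dividing $\dd$ it is $O(\No\p^{-1/2})$, and at a ramified prime it is $O(1)$. Thus $H_{\dd}$ is holomorphic and $O_F(C)$ in this half-plane, uniformly in $\dd$. If $\Pi=\Pi'$, then $H_{\dd}(1)=g_{\Pi}(\dd)H_{\Of}(1)$.

The functional equation and the Phragm\'en--Lindel\"of principle on $-1\leq\Re s\leq2$ give
\[
(s-1)L(s,\Pi\times\Pi')\ll_FC^9(1+|s|)^{O_F(1)}.
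\]
The lemma follows by Mellin inversion, after moving the contour to $\Re s=\frac{19}{20}$.
\end{proof}

\subsection{A large sieve that is uniform in the field}

\begin{prop}\label{pr:linnik}
For $0<\eta<1$ there is a number $M(\eta)$, independent of $F$, with the following property. Let $C$ be large in terms of $F$ and $\eta$, and let $\mathcal{P}$ be any set of primes with norms in $[C^{\eta},C]$. Then at most $M(\eta)$ representations $\Pi\in\mathfrak{F}(C)$ satisfy
\begin{equation}\label{eq:bias}
\Big|\sum_{\p\in\mathcal{P}}\frac{a_{\Pi}(\p)}{\No\p}\Big|\geq\eta.
\end{equation}
\end{prop}
\begin{proof}
We first sieve out the small primes, since we cannot afford to lose a factor $\log C$. Put $D=C^{222}$, let $\mathfrak{P}$ be the product of the primes of norm less than $C^{\eta}$, and set
\[
G_{\Pi}=\sum_{\dd\mid\mathfrak{P},\ \No\dd\leq D}\frac{a_{\Pi}(\dd)^2}{\No\dd}\geq1.
\]
Apply Lemma~\ref{lm:RS} with $\dd=\Of$, and sum over the powers of two $Y\in[C^{220},C^{221}]$. With Lemma~\ref{lm:mertens} we get
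\begin{equation}\label{eq:rG}
r_{\Pi}\log C\ll\sum_{\No\n\leq D}\frac{a_{\Pi}(\n)^2}{\No\n}
\leq G_{\Pi}\exp\Big(\sum_{C^{\eta}\leq\No\p\leq D}\frac{a_{\Pi}(\p)^2}{\No\p}\Big)\ll_{\eta}G_{\Pi}.
\end{equation}

Note that $g_{\Pi}(\p)/(1-g_{\Pi}(\p))=a_{\Pi}(\p)^2/\No\p$. Selberg's construction \cite[Section~6.5]{IK} therefore gives real weights $\rho_{\Pi}(\dd)$, supported on $\dd\mid\mathfrak{P}$ with $\No\dd\leq D$, such that
\[
\rho_{\Pi}(\Of)=1,\qquad|\rho_{\Pi}(\dd)|\leq1,\qquad
\sum_{\dd,\dd'}\rho_{\Pi}(\dd)\rho_{\Pi}(\dd')g_{\Pi}([\dd,\dd'])=\frac1{G_{\Pi}}.
\]
Put $b_{\Pi}(\n)=a_{\Pi}(\n)\sum_{\dd\mid\n}\rho_{\Pi}(\dd)$. There are $O_F(D^2)$ pairs $\dd,\dd'$. So for $Y\geq C^{9120}$, Lemma~\ref{lm:RS} gives
\begin{equation}\label{eq:gram}
\sum_{\n}\frac{b_{\Pi}(\n)b_{\Pi'}(\n)}{\No\n}W\Big(\frac{\No\n}{Y}\Big)=\delta_{\Pi=\Pi'}\frac{r_{\Pi}}{G_{\Pi}}+O_F(C^{-2}).
\end{equation}

Now let $k=\lceil10^4/\eta\rceil$, and let $\mathcal{M}$ be the set of products of $k$ distinct primes from $\mathcal{P}$. On $\mathcal{M}$ we have $b_{\Pi}=a_{\Pi}$, and the norms lie in $[C^{10^4},C^k]$. Mertens' theorem for $F$ gives $\sum_{\mathcal{P}}\No\p^{-1}\leq1+\log(1/\eta)$. Lemma~\ref{lm:mertens} and Cauchy--Schwarz then give
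\[
\sum_{\p\in\mathcal{P}}\frac{|a_{\Pi}(\p)|}{\No\p}\ll_{\eta}1,\qquad
\sum_{\p\in\mathcal{P}}\frac{a_{\Pi}(\p)^2}{\No\p^2}\ll_{\eta}C^{-\eta}.
\]
These bounds control the terms with a repeated prime in a $k$-th power, so that
\[
\sum_{\n\in\mathcal{M}}\frac{b_{\Pi}(\n)}{\No\n}
=\frac1{k!}\Big(\sum_{\p\in\mathcal{P}}\frac{a_{\Pi}(\p)}{\No\p}\Big)^k+O_{\eta}(C^{-\eta}).
\]

Suppose that $\Pi_1,\dots,\Pi_M$ are distinct and satisfy \eqref{eq:bias}. For suitable signs $e_i$ we obtain
\[
M\ll_{\eta}\sum_{\n\in\mathcal{M}}\frac1{\No\n}\sum_{i\leq M}e_ib_{\Pi_i}(\n).
\]
Apply Cauchy--Schwarz, using $\sum_{\mathcal{M}}\No\n^{-1}\ll_{\eta}1$. Cover the range of norms by $O_{\eta}(\log C)$ intervals $[Y,2Y]$, and extend the sum to all $\n$ by positivity. By \eqref{eq:gram} and \eqref{eq:rG},
\[
M^2\ll_{\eta}\sum_Y\sum_{\n}\frac{W(\No\n/Y)}{\No\n}\Big(\sum_{i\leq M}e_ib_{\Pi_i}(\n)\Big)^2
\ll_{\eta}M+O_F\Big(\frac{M^2\log C}{C^2}\Big).
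\]
For large $C$ the last term is absorbed by the left hand side. Hence $M\ll_{\eta}1$.
\end{proof}

\subsection{The action of $\Aut(F)$}

Let $I_j$ be the set of primes with $2^j<\No\p\leq2^{j+1}$. We call the index $j$ \emph{good} for $\pi$ if
\[
\sum_{\p\in I_j}\frac{A_{\pi}(\p)}{\No\p}>-\frac1{2j}.
\]

\begin{lemma}\label{lm:good}
Suppose that $\pi$ and the constituents of $\Ad\pi$ have analytic conductor at most $C$. If $j$ is good and $C^{\eta}\leq2^j\leq C$, then
\[
\sum_{\p\in I_j,\ \pi_{\p}\text{ unramified}}|\lambda_{\pi}(\p)|\gg_{\eta}2^jj^{-3/2}.
\]
\end{lemma}
\begin{proof}
Let $S_l$ be the sum of $|\lambda_{\pi}(\p)|^l/\No\p$ over these primes. The prime ideal theorem gives $\sum_{I_j}\No\p^{-1}=(1+o(1))/j$. At most $1/\eta$ primes of $I_j$ are ramified, and each has $A_{\pi}(\p)/\No\p\ll2^{-j/2}$. So \eqref{eq:A} gives $S_2\geq1/(3j)$, and Lemma~\ref{lm:mertens} gives $S_4\ll_{\eta}1$. By H\"older's inequality, $S_1\geq S_2^{3/2}S_4^{-1/2}\gg_{\eta}j^{-3/2}$.
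\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:amp}]
Put $C=Q^5$, $\eta=\min(\frac1{32},\frac{\theta}{20})$ and $n(\theta)=M(\eta)+2$. All constituents of $\Ad\pi$ lie in $\mathfrak{F}(C)$. Let $J=\lfloor\log_2L\rfloor-2$, and consider the indices $j\in[J/3,2J/3]$. For these we have $2^j\geq L^{1/4}\geq C^{\eta}$.

Suppose that at least $J/8$ of them are not good, and let $\mathcal{P}$ be the union of the corresponding sets $I_j$. Then
\[
\sum_{\p\in\mathcal{P}}\frac{A_{\pi}(\p)}{\No\p}\leq-\frac J8\cdot\frac{3}{4J}=-\frac3{32},
\]
so some constituent $\Pi$ satisfies \eqref{eq:bias}. The set $\mathcal{P}$ is defined by a condition on the norm, so it is stable under $\Aut(F)$. Every conjugate of $\Pi$ therefore satisfies \eqref{eq:bias} with the same $\mathcal{P}$. These conjugates lie in $\mathfrak{F}(C)$, and there are more than $M(\eta)$ of them. This contradicts Proposition~\ref{pr:linnik}.

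Hence fewer than $J/8$ indices are not good. There are at least $J/6-1$ disjoint pairs $\{j,J-j\}$ with $J/3\leq j<J/2$, so one pair consists of two good indices. The products $\p\p'$ with $\p\in I_j$ and $\p'\in I_{J-j}$ are distinct and have norm at most $L$. The theorem follows from Lemma~\ref{lm:good} and multiplicativity.
\end{proof}

\section{Sums over field elements in boxes}\label{sec:boxes}

We return to the totally real field $F$ and the algebra $B$ split only at $v_1$. From now on implied constants may depend on $\mathcal{X}$, on $\epsilon$, and on fixed lattices and compact sets.

Call an element of $F$ or $B$ \emph{narrow} if its images at $v_2,\dots,v_n$ are $O(1)$. Its \emph{size} is the Euclidean norm of its image at $v_1$. We often use that a box with side lengths $s_i$, in any position and orientation, contains $O(\prod_i(1+s_i))$ points of a fixed lattice. For example, a fixed fractional ideal has $O(1+s)$ narrow elements with $x_1$ in a given interval of length $s$.

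\subsection{Counting pairs with equal norm}

Let $B^0$ be the space of elements of trace zero. Identify $B_{v_1}$ with $M_2(\R)$, and let $g_1$ lie in a fixed compact subset of $GL_2(\R)$. For $Y\in B^0$ define $m=m(Y)$ and $b=b(Y)$ by
\begin{equation}\label{eq:coord}
g_1^{-1}Y_1g_1=\begin{pmatrix}p&p'+m\\p'-m&-p\end{pmatrix},\qquad b=\sqrt{p^2+p'^2}.
\end{equation}
Then $(\nrd Y)_1=m^2-b^2$. All estimates below are uniform in $g_1$.

\begin{lemma}\label{lm:pairs}
Let $X,A\geq1$. A fixed lattice in $B^0$ contains $O(AX^{3+\epsilon})$ pairs of narrow elements $Y,Y'$ of size $O(X)$ with
\[
\nrd Y=\nrd Y',\qquad|m(Y)-m(Y')|\leq A.
\]
\end{lemma}
\begin{proof}
The vectors $u=Y-Y'$ and $w=Y+Y'$ are orthogonal for the norm form. Write $u$ in a basis of $B^0$ and $w$ in the dual basis, and clear a fixed denominator. The coordinates then lie in the set $\mathcal{B}$ of narrow elements of $\Of$ of size $O(X)$, and
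\begin{equation}\label{eq:orth}
u^{(1)}w^{(1)}+u^{(2)}w^{(2)}+u^{(3)}w^{(3)}=0.
\end{equation}
Some coefficient of the linear form $m$ is $\gg1$ in absolute value, say that of $u^{(1)}$. So $u^{(2)}$ and $u^{(3)}$ leave $O(A)$ choices for $u^{(1)}$. In particular the case $u^{(2)}=u^{(3)}=0$ contributes $O(AX^3)$. By symmetry we may now assume $u^{(3)}\neq0$.

A non-zero narrow element of an ideal $\mathfrak{e}$ has size $\gg\No\mathfrak{e}$. Hence for $\No\mathfrak{e}\ll X$, each residue class modulo $\mathfrak{e}$ meets $\mathcal{B}$ in $O(X/\No\mathfrak{e})$ elements.

Let $\mathfrak{g}=(u^{(2)},u^{(3)})$. Given $u$ and $w^{(1)}$, equation \eqref{eq:orth} determines $w^{(2)}$ modulo $u^{(3)}\mathfrak{g}^{-1}$, and then $w^{(2)}$ determines $w^{(3)}$. So each $u$ admits $O(X^2\No\mathfrak{g}/\No(u^{(3)}))$ vectors $w$. Moreover,
\[
\sum_{u^{(2)}\in\mathcal{B}}\No\mathfrak{g}\leq\sum_{\dd\mid u^{(3)}}\No\dd\cdot\sharp(\dd\cap\mathcal{B})\ll X^{1+\epsilon}.
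\]
By the unit theorem each ideal has $O((\log2X)^{n-1})$ generators in $\mathcal{B}$. Thus $\sum_{u^{(3)}}\No(u^{(3)})^{-1}\ll X^{\epsilon}$, and the lemma follows.
\end{proof}

\subsection{A fourth derivative test}

The next sum has $n$ integer variables, but its phase involves only one embedding. Its summation range behaves like an interval of integers, so the saving does not depend on $n$.

\begin{lemma}\label{lm:vdc}
Let $\mathfrak{a}$ be a fixed fractional ideal and let $x_0\in F$. Let $V$ be smooth on $\R^n$, supported in a fixed bounded set, with each derivative $O(1)$. Let $\varphi$ be real and smooth on a neighbourhood of fixed radius of the projection of $\operatorname{supp}V$ to the first coordinate. Suppose that there each derivative of $\varphi$ is $O(1)$ and $|\varphi^{(4)}|+|\varphi^{(5)}|\gg1$. Then for $X^{14/5}\leq Z\leq X^{7/2}$ we have
\[
\sum_{x\in x_0+\mathfrak{a}}V\Big(\frac{x_1}{X},x_2,\dots,x_n\Big)e^{iZ\varphi(x_1/X)}
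\ll X^{1+\epsilon}\Big(\frac Z{X^4}\Big)^{1/14}.
\]
\end{lemma}
\begin{proof}
We may assume that $\epsilon$ is small and $X$ is large. Put $\sigma=(X^{4-\epsilon}/Z)^{1/14}$, so that $X^{1/30}\leq\sigma\leq X^{3/35}$. We will prove the bound $O(X/\sigma)$.

The points of the projected support with $|\varphi^{(4)}|\leq2/\sigma$ are covered by $O(1)$ intervals of length $O(1/\sigma)$. These contribute $O(X/\sigma)$. After multiplying $V$ by a fixed smooth function of $\sigma\varphi^{(4)}$, we may therefore assume $|\varphi^{(4)}|\geq1/\sigma$ on its support. Each derivative in the first variable now costs a factor $O(\sigma)$. Let $f(x)$ denote the resulting summand.

For $1\leq H\leq X$ let
\[
\mathcal{H}=\{h\in\mathfrak{a}\colon|h_1|\leq cH,\ |h_j|\leq c\text{ for }j\geq2\}.
\]
If $c$ is a large constant, then $\sharp\mathcal{H}\asymp H$. Averaging over shifts by $\mathcal{H}$ and applying Cauchy--Schwarz gives
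\[
\Big|\frac1X\sum_xf(x)\Big|^2\ll\frac1H+\frac1H\sum_{\substack{h\in\mathcal{H}-\mathcal{H}\\|h_1|\geq1}}\Big|\frac1X\sum_xf(x+h)\overline{f(x)}\Big|.
\]
We use this three times, with $H=\sigma^2$, $\sigma^4$ and $\sigma^8$. The result is
\begin{equation}\label{eq:diff}
\Big|\frac1X\sum_xf(x)\Big|^8\ll\sigma^{-8}+\sigma^{-14}\sum_{h,h',h''}\frac{|S(h,h',h'')|}{X}.
\end{equation}
Here $S(h,h',h'')$ is a sum of the original shape. Its amplitude obeys the same derivative bounds, and its support lies in that of $V$. Its phase is $\pm Z'\psi(x_1/X)$, where
\[
Z'=\frac{Z|h_1h_1'h_1''|}{X^3}\ll X^{1-\epsilon},\qquad
\psi(u)=\int_{[0,1]^3}\varphi'''\Big(u+\frac{sh_1+s'h_1'+s''h_1''}{X}\Big)\,ds\,ds'\,ds''.
\]
Since $\sigma^9=o(X)$, we have $|\psi'|\gg1/\sigma$ on the support.

Apply Poisson summation to $S(h,h',h'')$. The dual lattice is a fractional ideal. So a non-zero frequency $\xi$ has either $|\xi_1|\gg X^{-\epsilon/2}$, or $|\xi_j|\geq X^{\epsilon/2n}$ for some $j\geq2$. In the first case $X|\xi_1|$ exceeds both $Z'$ and $\sigma$ by a power of $X$. In both cases repeated integration by parts applies, and the non-zero frequencies contribute $O(X^{-10})$ in total.

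For $\xi=0$, each integration by parts in the first variable gains a factor $O(\sigma^2/Z')$. Thus $S(h,h',h'')\ll X^{-10}$ unless $Z'\leq\sigma^2X^{\epsilon}$, that is, unless
\[
|h_1h_1'h_1''|\leq\sigma^2X^{3+\epsilon}/Z.
\]
There are $O(\sigma^2X^{3+2\epsilon}/Z)$ such triples, and for them we use the trivial bound $S\ll X$. The last term of \eqref{eq:diff} is therefore $O(\sigma^2X^{-1+3\epsilon})$. This is $O(\sigma^{-8})$, because $\sigma^{10}\leq X^{6/7}$.
\end{proof}

\section{Bounds in the bulk}\label{sec:bulk}

Let $\phi$ be a Hecke--Maa\ss\ form with $t>0$ large, and let $g$ lie in a fixed compact subset of $G(\A_F)$. By right invariance we may assume that the finite part $g_f$ lies in a fixed finite set.

\subsection{Amplification and the pre-trace inequality}\label{sec:pretrace}

Fix an even function $h_0\geq0$ with $h_0(0)=1$, whose Fourier transform is smooth and supported in $[-\frac12,\frac12]$. Put $h(s)=h_0(s-t)+h_0(s+t)$. Let $k_0$ and $k$ be the point-pair invariants with Selberg transforms $h$ and $h^2$, viewed as functions of the hyperbolic distance $r$. By Lemma~\ref{lm:kernel}, the function $k$ is supported in $r\leq1$ and satisfies
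\begin{equation}\label{eq:kernel}
k(r)\ll t,\qquad k(r)=t^{1/2}\sum_{\pm}a_{\pm}(r)e^{\pm itr}+O(t^{-100}),\qquad a_{\pm}^{(j)}(r)\ll_jr^{-1/2-j}.
\end{equation}

For $\m$ coprime to $q$, let $M(\m)$ be the set of elements of $1+q\hat{\mathcal{O}}$ whose reduced norm generates $\m$. The Hecke operator
\[
T_{\m}f(g)=\No\m^{-1/2}\sum_{y\in M(\m)/K(q)}f(gy)
\]
acts on $\phi$ by $\lambda(\m)$. If $Z_{\dd}$ denotes translation by the central id\`ele attached to $\dd$, then
\begin{equation}\label{eq:hecke}
T_{\m}T_{\m'}^*=Z_{\m'}^{-1}\sum_{\dd\mid(\m,\m')}Z_{\dd}T_{\m\m'\dd^{-2}}.
\end{equation}
The centre acts on $\mathcal{X}$ through a finite group. We fix finite id\`eles $c$ representing this group, and write $Z_c$ for the corresponding translations.

Choose $x_{\m}$ of modulus one with $x_{\m}\lambda(\m)=|\lambda(\m)|$, and put
\[
\mathcal{A}=\sum_{\substack{\No\m\leq L\\(\m,q)=1}}x_{\m}T_{\m},\qquad
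\Lambda(L)=\sum_{\substack{\No\m\leq L\\(\m,q)=1}}|\lambda(\m)|.
\]
By \eqref{eq:hecke} we have $\mathcal{A}\mathcal{A}^*=\sum_c\sum_{\No\n\leq L^2}y_c(\n)Z_cT_{\n}$. A term of \eqref{eq:hecke} with $\m\m'\dd^{-2}=\n$ is determined by a factorization of $\n$ and an ideal $\dd$ of norm at most $L\No\n^{-1/2}$. Hence
\[
y_c(\n)\ll L^{1+\epsilon}\No\n^{-1/2}.
\]

Let $R$ be the composition of $\mathcal{A}$ with convolution by $k_0$. Then $R\phi=h(t)\Lambda(L)\phi$, and $h(t)\geq1$. By Cauchy--Schwarz, $|R\phi(g)|^2$ is at most the value of the kernel of $RR^*$ at $(g,g)$. With $U=F^{\times}\cap K(q)$, this gives
\begin{equation}\label{eq:pretrace}
\Lambda(L)^2|\phi(g)|^2\ll\sum_c\Big|\sum_{\No\n\leq L^2}\frac{y_c(\n)}{\No\n^{1/2}}
\sum_{\substack{\gamma\in\Gamma_c/U\\(\nrd\gamma)=(c)^2\n}}k(r_{\gamma})\Big|.
\end{equation}
Here $\Gamma_c$ consists of the elements of totally positive norm in the lattice coset $B\cap cg_f(1+q\hat{\mathcal{O}})g_f^{-1}$. The number $r_{\gamma}$ is the distance from $i$ to $g_1^{-1}\gamma_1g_1i$.

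The group $U^2$ has finite index in $\Of^{\times}$. So we can choose representatives $\nu$ for the totally positive elements modulo $U^2$ with $\nu_j\asymp1$ for $j\geq2$. Up to the factor $\sharp(U\cap\{\pm1\})$, summing over $\gamma$ modulo $U$ is the same as summing over all $\gamma$ whose norm is such a representative. We then have $\nu_1\asymp\No\n$. A dyadic subdivision yields
\begin{equation}\label{eq:dyadic}
\Lambda(L)^2|\phi(g)|^2\ll L^{1+\epsilon}\max_c\max_{1\ll X\ll L}\frac{|\Sigma(X)|}{X^2},\qquad
\Sigma(X)=\sum_{\gamma\in\Gamma_c}w(\nrd\gamma)k(r_{\gamma}).
\end{equation}
The weight $w$ depends on $c$ and $X$. We will only use that $|w|\leq1$, and that $w$ is supported on narrow totally positive $\nu$ with $X^2\leq\nu_1\leq2X^2$.

\subsection{Estimating the geometric expansion}

\begin{prop}\label{pr:geom}
For $1\ll X\ll t^{14/55}$ we have $\Sigma(X)\ll t^{1+\epsilon}X^2$.
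\end{prop}

Taking absolute values proves this only for $X\ll t^{1/4}$. To go further we remove the unknown weight $w$ by Cauchy--Schwarz and then sum over the trace of $\gamma$.

\begin{proof}
Write $\gamma=x+Y$ with $x\in F$ and $Y\in B^0$. Put $D=\nrd Y$, so that $\nu=\nrd\gamma=x^2+D$. In the coordinates \eqref{eq:coord} we have $\cosh r_{\gamma}=(x_1^2+m^2+b^2)/\nu_1$. Equivalently,
\begin{equation}\label{eq:dist}
\sinh\frac{r_{\gamma}}2=\frac{b}{\sqrt{x_1^2+D_1}},\qquad D_1=m^2-b^2.
\end{equation}
In each non-zero term we have $r_{\gamma}\leq1$. Hence $x_1,m,b\ll X$ and $r_{\gamma}\asymp b/X$. Since $B$ is definite at the other real places, $x$ and $Y$ are narrow.

\emph{Step 1: the trivial estimate.} There are $O(X^2)$ terms with $b\leq1$, and they contribute $O(tX^2)$. For $P,M\geq1$ there are $O(XMP^2)$ terms with $P<b\leq2P$ and $|m|\leq M$. By \eqref{eq:kernel} they contribute
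\begin{equation}\label{eq:trivial}
\ll t^{1/2}X^{3/2}MP^{3/2}.
\end{equation}
Thus $\Sigma(X)\ll tX^2+t^{1/2}X^4$, and we may assume $X\geq t^{1/4}$. Put
\[
E=X^4/t,\qquad\delta=X^{-1/14}.
\]
Our hypothesis $t\gg X^{55/14}$ gives $1\leq E\ll X^{1/14}$. By \eqref{eq:trivial}, the terms with $b\leq\delta X$ or $|m|\leq\delta X$ contribute $O(tX^2(1+\delta E^{1/2}))=O(tX^2)$.

The lattice coset containing $\Gamma_c$ is a finite disjoint union of sets $\mathfrak{X}+\mathfrak{Y}$, where $\mathfrak{X}$ is a coset of a fractional ideal and $\mathfrak{Y}$ is a lattice coset in $B^0$. Fix one of them, a sign $\pm$, and a dyadic parameter $\rho$ with $\delta\leq\rho\ll1$. Let $\mathfrak{Y}_{\rho}$ be the set of narrow $Y\in\mathfrak{Y}$ of size $O(X)$ with $\rho X<b\leq2\rho X$ and $|m|>\delta X$. Define
\[
S=\sum_{x\in\mathfrak{X}}\sum_{Y\in\mathfrak{Y}_{\rho}}w(x^2+D)\kappa(x,Y),\qquad
\kappa(x,Y)=\rho^{1/2}a_{\pm}(r_{x+Y})e^{\pm itr_{x+Y}}.
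\]
By \eqref{eq:kernel} it remains to prove that
\begin{equation}\label{eq:goal}
\frac t{\rho}|S|^2\ll t^2X^{4+\epsilon}.
\end{equation}

\emph{Step 2: Cauchy--Schwarz.} Divide the range of $m$ into $O(X/E)$ intervals $J$ of length $E$, and group the terms of $S$ according to $(x,D,J)$. For a given $J$, the number $D_1=m^2-b^2$ lies in an interval of length $O(EX+\rho^2X^2)=O(\rho^2X^2)$. Also $D$ is narrow and lies in a fixed fractional ideal. So there are $O(\rho^2X^4/E)$ triples. The weight is constant on each group, and therefore
\begin{equation}\label{eq:CS}
|S|^2\ll\frac{\rho^2X^4}{E}\sum_{\substack{Y,Y'\in\mathfrak{Y}_{\rho},\ \nrd Y=\nrd Y'\\|m-m'|\leq E}}
\Big|\sum_{x\in\mathfrak{X}}W_D(x)\kappa(x,Y)\overline{\kappa(x,Y')}\Big|.
\end{equation}
Here $m'=m(Y')$, and we have inserted the smooth majorant
\[
W_D(x)=W\Big(\frac{x_1^2+D_1}{X^2}\Big)\prod_{j\geq2}W_1(x_j),
\]
where $W_1\geq0$ is a fixed bump function equal to $1$ on a large interval. By Lemma~\ref{lm:pairs}, the pairs with $|m-m'|\leq1$ contribute $O(X^{4+\epsilon})$ to the sum in \eqref{eq:CS}.

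\emph{Step 3: the sum over the trace.} Suppose that $1<|m-m'|\leq E$, and put $b'=b(Y')$. Since $\delta X>E$, the numbers $m$ and $m'$ have the same sign. From $b^2-b'^2=m^2-m'^2$ we get $\delta\ll|b-b'|\ll E/\rho$. Thus $Z=2t|b-b'|/X$ satisfies
\[
X^{20/7}\ll Z\ll X^3/\rho\leq X^{43/14}.
\]
Differentiating \eqref{eq:dist} with respect to $b$, with $D_1$ fixed, shows that
\[
t(r_{x+Y}-r_{x+Y'})=2t\int_{b'}^{b}\frac{ds}{\sqrt{x_1^2+D_1+s^2}}=\pm Z\varphi\Big(\frac{x_1}{X}\Big).
\]
Here $\varphi$ is an average of the functions $\varphi_{\mu}(u)=(u^2+\mu^2)^{-1/2}$, with $\mu$ between $|m|/X$ and $|m'|/X$. On a neighbourhood of fixed radius of the support, $u^2+\mu^2\asymp1$. In terms of the Legendre polynomials $P_j$,
\[
\varphi_{\mu}^{(j)}(u)=(-1)^jj!\,(u^2+\mu^2)^{-\frac{j+1}2}P_j\Big(\frac{u}{\sqrt{u^2+\mu^2}}\Big).
\]
The polynomials $P_4$ and $P_5$ have no common zero, and $\mu$ varies by at most $E/X=o(1)$. Hence $|\varphi^{(4)}|+|\varphi^{(5)}|\gg1$.

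On the support we also have $r_{x+Y}\asymp\rho$, and each derivative of $r_{x+Y}$ with respect to $u=x_1/X$ is $O(\rho)$. The same holds for $Y'$. So by \eqref{eq:kernel} the amplitude has bounded derivatives. Lemma~\ref{lm:vdc} now bounds the sum over $x$ by $O(X^{1+\epsilon}(\rho X)^{-1/14})$.

By Lemma~\ref{lm:pairs} there are $O(EX^{3+\epsilon})$ pairs. Since $E\ll X^{1/14}$, the whole sum in \eqref{eq:CS} is $O(\rho^{-1/14}X^{4+\epsilon})$. Therefore
\[
\frac t{\rho}|S|^2\ll\rho^{13/14}\,\frac{tX^{8+\epsilon}}{E}\ll t^2X^{4+\epsilon},
\]
which is \eqref{eq:goal}.
\end{proof}

Combining the proposition with \eqref{eq:dyadic}, we obtain a bound that holds on every congruence surface.

\begin{cor}\label{cor:bulk}
For $1\leq L\leq t^{14/55}$ and $g$ in a fixed compact set we have
\[
\Lambda(L)^2|\phi(g)|^2\ll t^{1+\epsilon}L.
\]
\end{cor}

\section{The endgame}\label{sec:endgame}

\subsection{Distinguishing the conjugates}

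\begin{lemma}\label{lm:distinct}
Suppose that $B$ splits at the real place $v_1$ only, and let $\pi$ come from a Hecke--Maa\ss\ form on $\mathcal{X}$. Then each constituent of $\Ad\pi$ has $\sharp\Aut(F)$ distinct conjugates.
\end{lemma}
\begin{proof}
The representation $\pi_{v_1}$ has trivial central character and an $SO_2(\R)$-fixed vector. So the parameter of $\Ad\pi$ at $v_1$ is $|\cdot|^{2it}\oplus1\oplus|\cdot|^{-2it}$. For $j\geq2$, the representation $\pi_{v_j}$ is the discrete series of weight two. The parameter of $\Ad\pi$ at $v_j$ is then the sum of $\sgn$ and an irreducible representation of dimension two.

The local parameters of a constituent $\Pi$ are summands of these. Hence $v_1$ is the only real place at which the parameter of $\Pi$ is a sum of characters of the form $|\cdot|^s$. An automorphism of $F$ that fixes $\Pi$ must therefore fix the embedding $v_1$, and so it is the identity.
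\end{proof}

\subsection{Proof of the main theorems}

Forms with bounded spectral parameters span a finite dimensional space, so we may ignore them. The arithmetic conductor of $\pi$ is bounded in terms of $\mathcal{X}$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
The space $\mathcal{X}$ is compact, since $F\neq\Q$. We have $C(\pi)\leq Q$ for some $Q\asymp t^2$. Take $L=t^{14/55}\geq Q^{1/9}$. By Lemma~\ref{lm:distinct}, Theorem~\ref{th:amp} applies with $n_0=n(1/9)$. The primes it uses are too large to divide $q$, so $\Lambda(L)\gg L(\log L)^{-3}$. Corollary~\ref{cor:bulk} gives
\[
|\phi(g)|^2\ll t^{1+\epsilon}L^{-1}=t^{\frac{41}{55}+\epsilon}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:all}]
Let $\eta>0$ be small in terms of $\epsilon$. It suffices to show that each range $H\leq t\leq H^2$, with $H$ large, contains $O_{\eta}(1)$ exceptions. For $\pi$ in this range, the analytic conductors of $\pi$ and of the constituents of $\Ad\pi$ are at most $C=H^{17}$. Let $J=\lceil\eta\log_2C\rceil$, and call $\pi$ exceptional if no $j\in[J,2J)$ is good for $\pi$.

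Put $\mathcal{P}=\bigcup_{J\leq j<2J}I_j$. An exceptional $\pi$ satisfies
\[
\sum_{\p\in\mathcal{P}}\frac{A_{\pi}(\p)}{\No\p}\leq-\frac{\log2}{2},
\]
so some constituent $\Pi$ satisfies \eqref{eq:bias}. The quadratic characters that can occur lie in a fixed finite set, and the prime ideal theorem rules them out. Hence $\Pi$ is a representation of $GL_2$ or $GL_3$, and it determines $\Ad\pi$.

By Proposition~\ref{pr:linnik} there are at most $M(\eta)$ choices for $\Pi$. The lift $\Ad\pi$ determines $\pi$ up to a twist \cite[Theorem~4.1.2]{Ra}. The twisting character has bounded conductor and its square is trivial at infinity, so it lies in a finite set. This leaves $O_{\eta}(1)$ exceptional $\pi$.

Now let $j\in[J,2J)$ be good for $\pi$. Let $l\ll1/\eta$ be the largest integer with $L:=2^{(j+1)l}\leq t^{14/55}$. Then $L\gg t^{14/55-34\eta}$. Each $|\lambda(\p)|$ with $\p\in I_j$ is $O(2^{7j/64})$, which is negligible compared with the sum in Lemma~\ref{lm:good}. Summing over products of $l$ distinct primes from $I_j$ therefore gives
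\[
\Lambda(L)\gg_{\eta}(2^jj^{-3/2})^l\gg_{\eta}Lt^{-\eta}.
\]
Corollary~\ref{cor:bulk} yields $|\phi(g)|^2\ll t^{41/55+36\eta+\epsilon}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:hilbert}]
Put $T_v=1+|t_v|$ and $T=\prod_{v\in S}T_v$. We repeat Section~\ref{sec:pretrace} with the kernel $\prod_{v\in S}k_v$. If $t_v$ is large, $k_v$ is defined as there. If $t_v$ is bounded, $k_v$ is the convolution square of a fixed non-negative bump function with small support. In both cases $k_v(r)\ll T_v(1+T_vr)^{-1/2}$.

We estimate the geometric side in absolute value. Take dyadic numbers $\rho_v\in[T_v^{-1},1]$ for $v\in S$, put $\rho_v=1$ at the other real places, and let $\rho=\prod_v\rho_v$. We count the $\gamma$ modulo $U$ with $\No(\nrd\gamma)\asymp X^2$ and $r_{\gamma,v}\leq\rho_v$ for all $v\in S$.

Multiplying by a unit, we may arrange that $(\nrd\gamma)_v^{1/2}\rho_v\asymp(X\rho)^{1/n}$ at every real place. Then $x_v,m_v\ll(X\rho)^{1/n}/\rho_v$ and $b_v\ll(X\rho)^{1/n}$ for $v\in S$. At the other real places all four coordinates are $O((X\rho)^{1/n})$. If $X\rho\geq1$, this box contains $O(X^4\rho^2)$ lattice points. Otherwise we enlarge the $\rho_v$ until $X\rho\asymp1$, and obtain $O(X^2)$ points.

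On the dyadic piece indexed by $(\rho_v)$ the kernel is $O((T/\rho)^{1/2})$. The analogue of $\Sigma(X)$ is therefore $O(T^{\epsilon}(TX^2+T^{1/2}X^4))$. For $L=T^{1/4}$ we get $\Lambda(L)^2|\phi(g)|^2\ll T^{1+\epsilon}L$. Since $C(\pi)\ll T^2$, Theorem~\ref{th:amp} gives $\Lambda(L)\gg L(\log L)^{-3}$. Hence $|\phi(g)|^2\ll T^{3/4+\epsilon}$.
\end{proof}

\appendix

\section{Evaluation of the kernel}

\begin{lemma}\label{lm:kernel}
The kernel $k$ of Section~\ref{sec:pretrace} is supported in $r\leq1$ and satisfies \eqref{eq:kernel}, with functions $a_{\pm}$ that are smooth on $(0,\infty)$ and vanish for $r\geq1$.
\end{lemma}
\begin{proof}
We use the inversion formulae for the Selberg transform \cite[Section~1.8]{Iw}. Since $h^2\geq0$ and the spherical functions are bounded by one,
\[
|k(r)|\leq\frac1{4\pi}\int_{\R}h(s)^2s\tanh(\pi s)\,ds\ll t.
\]
We also have
\[
k(r)=-\frac1{\sqrt2\,\pi}\int_r^{\infty}\frac{f'(u)\,du}{\sqrt{\cosh u-\cosh r}},\qquad
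f(u)=\frac1{2\pi}\int_{\R}h(s)^2e^{isu}\,ds.
\]
Expanding $h^2$ gives $f(u)=2\cos(tu)f_1(u)+f_2(u)$. The functions $f_1$ and $f_2$ are even, smooth and supported in $[-1,1]$. The first is independent of $t$, and each derivative of the second is $O(t^{-100})$. In particular $f_2'(u)\ll t^{-100}|u|$, so $f_2$ contributes $O(t^{-100})$.

In the remaining integral put $u=r+y$, and use $\cosh(r+y)-\cosh r=2\sinh(\frac y2)\sinh(r+\frac y2)$. This gives the expansion in \eqref{eq:kernel} with
\[
a_{\pm}(r)=t^{1/2}\int_0^{\infty}e^{\pm ity}y^{-1/2}\Phi_{\pm}(r,y)\,dy.
\]
Here $\Phi_{\pm}$ vanishes for $r+y\geq1$, and $\partial_r^j\partial_y^l\Phi_{\pm}\ll_{j,l}(r+y)^{-1/2-j-l}$. The partial integrals of $e^{\pm ity}y^{-1/2}$ are $O(t^{-1/2})$. One integration by parts therefore yields
\[
a_{\pm}^{(j)}(r)\ll\int_0^{\infty}|\partial_r^j\partial_y\Phi_{\pm}(r,y)|\,dy\ll_jr^{-1/2-j}.\qedhere
\]
\end{proof}

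\end{document}
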